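\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\p}{\partial}
\newcommand{\e}{\epsilon}
\newcommand{\mC}{\mathcal{C}}
\newcommand{\mF}{\mathcal{F}}
\newcommand{\mM}{\mathcal{M}}
\newcommand{\mR}{\mathcal{R}}
\newcommand{\mT}{\mathcal{T}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Diff}{Diff}

\title{Constrained deformations of mean-convex boundaries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the homotopy type of several spaces defined by a condition on the interior geometry of a manifold together with mean-convexity of its boundary. On a compact orientable 3-manifold, the space of metrics with positive Ricci curvature and mean-convex boundary is empty or contractible. A corresponding result holds for every open curvature condition, once closed minimal surfaces are excluded. The space of closed mean-convex surfaces in $\R^3$ is homotopy equivalent to the space of embedded handlebodies, in every genus. In every dimension the space of two-convex embedded spheres in Euclidean space is contractible, as conjectured by Buzano, Haslhofer and Hershkovits. The proofs use no flow with surgery. They rest on a procedure that lowers the critical values of a family of plurisubharmonic functions, and on a conformal deformation to negative sectional curvature.
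\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $X^n$ be a compact manifold with nonempty boundary. A Riemannian metric on $X$ can be constrained in two places: in the interior, through its curvature tensor, and along $\p X$, through the mean curvature $H$. We always ask that the boundary be mean-convex, that is $H>0$. For each choice of interior constraint there are then two questions. Which manifolds carry such a metric, and what is the homotopy type of the space of all of them?

When $n=3$ and the constraint is positive scalar curvature, Carlotto and Li answered the first question and proved that the moduli space is path-connected \cite{CL1}. They later showed that the space of metrics is contractible \cite{CL2}. Their method, which doubles the manifold and runs Ricci flow, is tied to the scalar curvature. Much less is known under stronger constraints, such as positive Ricci curvature. The same is true under the strongest constraint of all, in which the ambient geometry is frozen and only the boundary may move. In this article we answer both questions in these settings.

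By a \emph{curvature condition} we mean a nonempty, open, $O(3)$-invariant set $\mC$ of algebraic curvature tensors on $\R^3$. Let $\mR_\mC(X)$ be the space of metrics on $X^3$ whose curvature tensor lies in $\mC$ at every point. A \emph{horizon} is a closed embedded minimal surface in the interior of $X$. Let $\mM_\mC(X)\subset\mR_\mC(X)$ consist of the metrics with mean-convex boundary and no horizons.

\begin{thm}\label{thm:A}
Let $X^3$ be a connected, orientable, compact manifold with nonempty boundary, and let $\mC$ be a curvature condition. Then $\mM_\mC(X)\neq\emptyset$ if and only if $X$ is a handlebody. In that case the inclusion $\mM_\mC(X)\to\mR_\mC(X)$ is a homotopy equivalence, and both spaces have the homotopy type of the space of continuous maps $X\to\mC$. In particular, $\mM_\mC(X)$ is contractible if $\mC$ is convex.
\end{thm}

Non-negative Ricci curvature and mean-convex boundary together rule out horizons (Lemma \ref{lem:Frankel}). Hence:

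\begin{cor}\label{cor:Ric}
On a connected, orientable, compact 3-manifold with nonempty boundary, the space of metrics with positive Ricci curvature and mean-convex boundary is either empty or contractible. The same holds for positive sectional curvature.
\end{cor}

We next freeze the ambient metric. A \emph{domain} in a manifold $N$ is a compact, connected, smooth submanifold of codimension zero with nonempty boundary.

\begin{thm}\label{thm:B}
Let $N^3$ be an orientable Riemannian manifold without boundary. Every mean-convex domain in $N$ without horizons is a handlebody, and the space of such domains is homotopy equivalent, by inclusion, to the space of all handlebodies in $N$.
\end{thm}

The condition on horizons is automatic if $N$ has non-negative Ricci curvature or is a Cartan--Hadamard manifold. So the theorem describes all mean-convex domains in $\R^3$, $S^3$ and $\mathbb H^3$. For instance:

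\begin{cor}\label{cor:R3}
For every $\gamma\geq0$, the space of closed, connected, embedded mean-convex surfaces of genus $\gamma$ in $\R^3$ is homotopy equivalent to the space of genus $\gamma$ handlebodies in $\R^3$. In particular, two such surfaces are isotopic through mean-convex surfaces if and only if they are smoothly isotopic.
\end{cor}

The case of spheres extends to all dimensions. A hypersurface is \emph{two-convex} if the sum $\lambda_1+\lambda_2$ of its two smallest principal curvatures is positive. For surfaces this is mean-convexity.

\begin{thm}\label{thm:C}
For every $n\geq3$, the space of two-convex embedded $(n-1)$-spheres in $\R^n$ is contractible.
\end{thm}

Buzano, Haslhofer and Hershkovits proved that this space is path-connected and conjectured that it is contractible \cite{BHH1}. Our proof of Theorem \ref{thm:C} uses no information on diffeomorphism groups.

\subsection{Connection to the scalar curvature case}

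On closed orientable 3-manifolds, Marques \cite{Mar} proved that the moduli space of metrics of positive scalar curvature is path-connected, and Bamler and Kleiner \cite{BK} proved that the space itself is empty or contractible. The papers \cite{CL1,CL2} reduce the case of mean-convex boundary to an equivariant version of these results, by deforming the boundary until it is totally geodesic. B\"ar and Hanke \cite{BH} gave a general form of that deformation.

We move in the opposite direction: we shrink the manifold until the mean curvature of its boundary is very large. This leaves the interior geometry untouched, which is why any curvature condition is allowed. The price is that a mean-convex boundary cannot be pushed across a horizon. For positive scalar curvature, Theorem \ref{thm:A} thus complements \cite{CL2}: the subspace of metrics without horizons is also empty or contractible.

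\subsection{Related results for mean-convex boundaries}

That a mean-convex 3-manifold without horizons is a handlebody goes back to Meeks, Simon and Yau \cite{MSY}. Lawson and Michelsohn \cite{LM} constructed mean-convex neighborhoods of complexes of codimension two. Sha \cite{Sha} and Wu \cite{Wu} related $p$-convexity of the boundary to handle decompositions, and Harvey and Lawson \cite{HL} developed the theory of $p$-plurisubharmonic functions that we use.

The earlier results on the corresponding spaces that are known to us are the following:
\begin{itemize}
\item Ach\'e, Maximo and Wu \cite{AMW} proved that the space of metrics with positive Ricci curvature and \emph{convex} boundary on $D^3$ is path-connected, and that its moduli space is contractible.
\item Buzano, Haslhofer and Hershkovits found the path components of the spaces of two-convex spheres \cite{BHH1} and tori \cite{BHH2} in $\R^n$, using mean curvature flow with surgery.
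\item Buzano and Maillot \cite{BM} found the path components of the spaces of mean-convex spheres and Heegaard tori in 3-manifolds of non-negative Ricci curvature.
\end{itemize}
Bamler and Kleiner suggested in \cite{BK} that their theory of partial homotopies could be adapted to two-convex mean curvature flow. We take a different route.

\subsection{Outline of the proofs}

Call a metric \emph{tame} if its boundary is two-convex and it admits a function whose Hessian has positive trace on every 2-plane. In Section \ref{sec:top} we show that, for mean-convex 3-manifolds, tameness is equivalent to the absence of horizons.

The analytic core of the paper is Proposition \ref{pro:thin}. Given a family of tame metrics and a second, arbitrary family of metrics, it shrinks $X$ through domains that are two-convex for the first family to domains that are two-convex for the second. The proof lowers the critical values of a family of functions, by digging thin canals along their descending trajectories. For a single Morse function this idea appears in \cite{LM,Sha}, and in the work of Cieliebak and Eliashberg on Stein structures \cite[Chapter 10]{CE}. In families the critical points degenerate and the trajectories break. We deal with this by working from the bottom up, along centre-stable manifolds of a fixed gradient flow.

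Proposition \ref{pro:thin} reduces Theorems \ref{thm:A} and \ref{thm:B} to a statement with no interior constraint: the space of tame metrics on a handlebody is weakly contractible. The key observation, in Section \ref{sec:tools}, is that every tame metric is conformal to one with negative sectional curvature and convex boundary. On a simply connected manifold, the Cartan--Hadamard theorem then removes all critical points but one, and does so continuously in families. With Hatcher's theorem \cite{Hat} this settles the case of the ball. Higher genus follows in Section \ref{sec:genus} by induction, cutting along discs that are adapted to the gradient flow. The surgery on discs used there is the standard one for disc complexes (cf.\ \cite{McC}). Theorem \ref{thm:C} is proved in Section \ref{sec:spheres}.

\subsection{Applications and perspectives}

By Theorem \ref{thm:B}, every loop of Heegaard surfaces in $S^3$, with a chosen side, is homotopic to a loop of mean-convex surfaces. By Corollary \ref{cor:Ric}, every smooth bundle of orientable 3-dimensional handlebodies over a compact manifold carries fibrewise metrics with positive Ricci curvature and mean-convex boundary, and these are unique up to homotopy.

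We do not settle the question, raised in \cite{CL1}, of whether the space of metrics with positive scalar curvature and mean-convex boundary on $D^n$ is connected for $n\geq4$. Such metrics may have horizons, and their boundary need not be two-convex.

\subsection{Notation and conventions}

\begin{itemize}
\item Principal curvatures are taken with respect to the outward normal, so that round balls are convex. All convexity conditions are strict.
\item Spaces of metrics, functions and domains carry the $C^\infty$ topology. Those in the statements above are metrizable Fr\'echet manifolds, so by \cite{Pal} it suffices to prove weak homotopy equivalences.
\item Families are parametrized by compact manifolds $K$, possibly with corners. As our conditions are open, we take them to be smooth unless we say otherwise.
\item A \emph{defining function} for $X$ is a smooth function that is negative in the interior and vanishes, with nonzero differential, on $\p X$.
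\end{itemize}

\section{Topological characterization}\label{sec:top}

\subsection{Plurisubharmonic functions}

Let $(X^n,g)$ be compact and connected, with nonempty boundary and $n\geq3$.

\begin{defi}
A function $f$ is \emph{strictly 2-plurisubharmonic} (\emph{strictly 2-psh}) if $\tr_P\nabla^2f>0$ for every tangent 2-plane $P$. For $\Lambda\geq0$, a $C^2$ function $u$ is \emph{$(g,\Lambda)$-admissible} at $x$ if
\[
\tr_P\nabla^2u>\Lambda|du|\qquad\text{for every 2-plane }P\subset\ker du(x).
\]
When $\Lambda=0$ we say \emph{$g$-admissible}. The metric $g$ is \emph{tame} if $\p X$ is two-convex and $X$ carries a strictly 2-psh function. The space of tame metrics is denoted by $\mT(X)$.
\end{defi}

At a regular point, $(g,\Lambda)$-admissibility says that the level set satisfies $\lambda_1+\lambda_2>\Lambda$. At a critical point it concerns all 2-planes. It is an open condition on 2-jets, and it is preserved by composition with functions of positive derivative. Since $\nabla^2e^{Au}=Ae^{Au}(\nabla^2u+A\,du\otimes du)$, a function $u$ that is admissible on a compact set makes $e^{Au}$ strictly 2-psh there for all large $A$. Note also that a two-convex subdomain of a tame manifold is tame.

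\begin{lem}\label{lem:def}
A tame metric admits a strictly 2-psh defining function. For a family of tame metrics, such functions can be chosen smoothly.
\end{lem}

\begin{proof}
Any defining function $b$ is admissible along $\p X$. After replacing it by $e^{Ab}-1$, we may assume that it is strictly 2-psh on a collar $\{b\geq-2c\}$. Let $w$ be strictly 2-psh on $X$, and take $\delta>0$ with $|\delta w|<c/4$. Use a regularized maximum of $b$ and $\delta w-c$ on the collar, and $\delta w-c$ elsewhere. A regularized maximum is convex and non-decreasing in each variable, and its two partial derivatives sum to one, so the result is strictly 2-psh. The condition is convex in the function and open in the metric, so a partition of unity gives the last assertion.
\end{proof}

\subsection{Horizons}

\begin{prop}\label{pro:horizon}
A compact Riemannian 3-manifold with mean-convex boundary is tame if and only if it has no horizons.
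\end{prop}

\begin{proof}
A strictly 2-psh function is strictly subharmonic on every minimal surface. So a tame manifold has no horizons.

Suppose that $X$ is not tame. We begin with a duality argument from \cite{HL}. Let $G$ be the compact bundle of tangent 2-planes. The functions $P\mapsto\tr_P\nabla^2\varphi$, for $\varphi\in C^\infty(X)$, form a linear subspace of $C^0(G)$ that contains no positive function. By the Hahn--Banach theorem there is a probability measure $m$ on $G$ with
\begin{equation}\label{eq:HB}
\int_G\tr_P\nabla^2\varphi\,dm=0\qquad\text{for all }\varphi\in C^\infty(X).
\end{equation}
Let $S\subset X$ be the projection of the support of $m$.

We claim that $S$ cannot lie locally in a smooth region and touch its boundary at a point $x$ where $H>0$. Otherwise there is a function $\psi$, admissible at $x$, whose restriction to $S$ has a local maximum $\psi(x)=0$. Subtracting $d(x,\cdot)^4$ and passing to $e^{A\psi}-1$, we may assume that the maximum is strict and that $\psi$ is strictly 2-psh near $x$. Let $\chi$ be smooth and convex, with $\chi=0$ on $(-\infty,-\e]$ and $\chi'>0$ on $(-\e,\infty)$. For small $\e$ there is a smooth $\varphi$ that equals $\chi(\psi)$ near the points of $S$ close to $x$, and vanishes near the rest of $S$. This $\varphi$ contradicts \eqref{eq:HB}.

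Embed $X$ in a closed Riemannian manifold. A \emph{strong barrier} is a smoothly moving compact region whose outward velocity is strictly less than that of mean curvature flow. If a strong barrier started away from $S$ and later met it, then at the first contact its outward velocity would be non-negative. Its complement would thus be mean-convex at that point, against the claim. So the static set $S\times[0,\infty)$ avoids all strong barriers. By \cite{HW} it is a weak set flow, and is therefore contained in the level set flow of $X$. Hence that flow never becomes extinct. By White's theorem \cite[Theorem 11.1]{Whi}, the flow of a compact mean-convex region in a 3-manifold either becomes extinct or converges to a set whose boundary is a finite union of smooth closed minimal surfaces. So $X$ has a horizon.
\end{proof}

We also need a form of Frankel's argument \cite{Fra}.

\begin{lem}\label{lem:Frankel}
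If $(X^3,g)$ satisfies $\Ric\geq-2\kappa^2$ and $H>2\kappa$ for some $\kappa\geq0$, then it has no horizons.
\end{lem}

\begin{proof}
Otherwise take a shortest geodesic from $\p X$ to a horizon, parametrized by $t\in[0,\ell]$. Let $E_1,E_2$ be parallel orthonormal normal fields along it, and $\phi(t)=\cosh\kappa(\ell-t)$. The sum of the second variations of length in the directions $\phi E_1$ and $\phi E_2$ is at most
\[
2\int_0^\ell(\phi'^2+\kappa^2\phi^2)\,dt-H\phi(0)^2=\cosh(\kappa\ell)\big(2\kappa\sinh(\kappa\ell)-H\cosh(\kappa\ell)\big)<0,
\]
which is impossible.
\end{proof}

\begin{cor}\label{cor:handle}
A connected, orientable, compact 3-manifold with nonempty mean-convex boundary and no horizons is a handlebody.
\end{cor}

\begin{proof}
By Proposition \ref{pro:horizon} and Lemma \ref{lem:def} it has a strictly 2-psh defining function, which we may take to be Morse. All its critical points have index $0$ or $1$.
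\end{proof}

\begin{rmk}\label{rmk:open}
By Proposition \ref{pro:horizon}, having no horizons is an open condition among mean-convex metrics. In a fixed 3-manifold, containing a horizon is also an open condition on a domain. So the domains in Theorem \ref{thm:B} form a union of components of the space of all mean-convex domains.
\end{rmk}

\section{Deforming the boundary to large curvature}\label{sec:thin}

This section is devoted to the following statement.

\begin{prop}\label{pro:thin}
Let $X^n$ be compact and connected, $n\geq3$. Let $(g_s)_{s\in K}$ be a family of tame metrics, $(g_s')_{s\in K}$ any family of metrics, and $\Lambda\geq0$. Then there is a family of embeddings $h_{s,t}\colon X\to X$, $t\in[0,1]$, with $h_{s,0}=\mathrm{id}$, such that:
\begin{enumerate}
\item[i)] $h_{s,t}(X)$ is two-convex for $g_s$, for all $s$ and $t$;
\item[ii)] the boundary of $h_{s,1}(X)$ satisfies $\lambda_1+\lambda_2>\Lambda$ for $g_s'$, for all $s$.
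\end{enumerate}
\end{prop}

\subsection{Gradient flows}\label{subs:flow}

Let $\mF(X)$ be the space of defining functions whose Hessian, at each critical point, is positive definite on some hyperplane. It is open in the space of smooth functions vanishing on $\p X$, and it contains every admissible defining function.

Critical points of functions in $\mF(X)$ have corank at most one. By Thom's transversality theorem, a family in $\mF(X)$ can be perturbed so that only singularities $A_k$ with $k\leq\dim K+1$ occur. Every member then has finitely many critical points. We call such a family \emph{generic}.

Let $(f_s)$ be generic, and let $Z_s$ be the gradient of $f_s$ for some family of metrics. It points outward along $\p X$, so backward orbits exist for all time and converge to critical points. Let $p$ be a critical point of $f_{s_0}$ that is not a nondegenerate minimum. The linearization of $Z_{s_0}$ at $p$ has one non-positive eigenvalue and $n-1$ positive ones. We apply the centre-stable manifold theorem \cite[Chapter 5]{Shu}, with $s$ as additional variables. For $s$ near $s_0$ it gives short arcs $c_s$, of class $C^r$ jointly in $s$ for any prescribed finite $r$, such that:
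\begin{itemize}
\item $Z_s$ is tangent to $c_s$;
\item $c_s$ contains every forward orbit that stays in a fixed small neighborhood of $p$, and in particular every critical point of $f_s$ there.
\end{itemize}
On $c_{s_0}$ the field $Z_{s_0}$ vanishes only at $p$. We call an end of $c_{s_0}$ \emph{rising} if $Z_{s_0}$ points away from $p$ there, and \emph{falling} otherwise. These directions persist for $s$ near $s_0$. The value of $f_{s_0}$ is below $f_{s_0}(p)$ at a falling end, and above it at a rising end.

\subsection{Lowering critical values}

Let $g_s,g_s',\Lambda$ be as in Proposition \ref{pro:thin}. By Lemma \ref{lem:def}, choose a generic family of strictly 2-psh defining functions for $g_s$. Rescale it and add $1$, to obtain functions $0<f_s\leq1$ that equal $1$ on $\p X$. Let $Z_s$ be the $g_s$-gradient of $f_s$. These vector fields stay fixed throughout the construction, and ``critical point'' will mean a zero of $Z_s$.

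\begin{defi}
A \emph{stage} is a continuous family $u_s\in C^2(X)$, with $u_s\leq f_s$ everywhere and $u_s=f_s$ near $\p X$, such that:
\begin{enumerate}
\item[(S1)] $Z_s(u_s)\geq c|Z_s|^2$ and $|du_s|\leq C|Z_s|$ on $\{u_s\geq0\}$, for some constants $c,C>0$;
\item[(S2)] $u_s$ is $g_s$-admissible on $\{u_s\geq0\}$;
\item[(S3)] $u_s$ is $(g_s',\Lambda)$-admissible on $\{u_s=0\}$.
\end{enumerate}
\end{defi}

The family $f_s$ is a stage, since (S3) is vacuous for it. By (S1), the set $\{u_s<0\}$ is invariant under the backward flow of $Z_s$. Our goal is a stage that is negative at all critical points.

For each $s_0$ and each critical point $p$ of $f_{s_0}$, choose a \emph{chart}. It consists of small closed balls $U'\Subset U$ around $s_0$, an open neighborhood $B$ of $p$, and a number $\kappa<f_{s_0}(p)$. We require that every critical point in $U\times B$ satisfy $f_s>\kappa$. If $p$ is a nondegenerate minimum, we require that $B$ contain exactly one critical point for each $s\in U$. Otherwise we require, for $s\in U$, that all critical points in $B$ lie in a short middle part of $c_s$, that $Z_s\neq0$ on the rest of $c_s$, and that $f_s<\kappa$ at the falling ends and $f_s>\kappa$ at the rising ends.

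\begin{lem}\label{lem:lower}
Let $(U',U,B,\kappa)$ be a chart. Let $u$ be a stage that is negative at all critical points where $f_s<\kappa$. Then there is a stage $\tilde u\leq u$ that is negative at all critical points in $U'\times B$.
\end{lem}

\begin{proof}
We drop the subscript $s$; all choices are made continuously in $s\in U$. The constants $c,C$ may change from line to line. They depend on $u$, on the chart and on the metrics, but not on the parameters $\eta,r_0,\beta$ introduced below.

\smallskip
\emph{Step 1: a distance function that increases along the flow.}
Suppose first that $p$ is not a nondegenerate minimum. The backward orbit of a falling end of $c_s$ converges to a critical point with $f<\kappa$, so it enters $\{u<0\}$ and stays there. By compactness this happens within a time that is bounded over $U$. Prolong each falling end along its backward orbit for a fixed time, long enough that a final piece of the prolongation lies in $\{u<0\}$.

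The resulting arc is embedded. Indeed, a forward orbit starting on $c_s$ can leave $c_s$ only through a rising end, after which $f>\kappa$, so it never reaches a prolongation.

Choose $C^3$ coordinates $(z,x)\in I\times\R^{n-1}$ on a tubular neighborhood, in which the arc is $\{x=0\}$. As $Z$ is tangent to the arc, its $x$-component is $M(z)x+O(|x|^2)$. If $c_s$ is short and $U$ is small, we can arrange that $M$ has positive definite symmetric part on $c_s$, because $n-1$ eigenvalues at $p$ are positive. On the prolongations $Z(z)\neq0$. Replacing $x$ by $e^{\phi(z)}x$ adds $\phi'Z(z)$ times the identity to $M$. Choose $\phi$ constant on the middle part of $c_s$, with $\phi'Z(z)$ non-negative everywhere and large on the prolongations. Then, near the whole arc,
\begin{equation}\label{eq:expand}
Z(|x|^2)\geq c|x|^2,\qquad\text{and hence}\qquad|Z|\geq c|x|.
\end{equation}

Let $\omega(z)\geq0$ be smooth and convex, with $|\omega'|\leq1$, positive at the rising ends and zero away from them. Set
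\[
\rho=\sqrt{|x|^2+\omega(z)^2}.
\]
Near a rising end we have $|Z|\geq c$ and $\omega'Z(z)\geq0$. Together with \eqref{eq:expand} this gives
\begin{equation}\label{eq:rho}
Z(\rho^2)\geq0,\qquad\rho\leq C|Z|,\qquad|d\rho|\leq C.
\end{equation}
Put $r=|x|$. Let $\Pi$ be the non-negative quadratic form $|dx|^2-dr^2$ where $x\neq0$, and $|dx|^2$ where $x=0$. The coordinate Hessian of $\rho$ is
\[
\rho^{-1}\big(|dx|^2+(\omega'^2+\omega\omega'')\,dz^2-d\rho^2\big),
\]
and by the Cauchy--Schwarz inequality this is at least $\Pi/\rho$. So for either of the metrics $g,g'$,
\begin{equation}\label{eq:hessrho}
\nabla^2\rho\geq\Pi/\rho-C.
\end{equation}

If $p$ is a nondegenerate minimum, we use instead normal coordinates $x\in\R^n$ centred at the critical point, with no variable $z$, and $\rho=|x|$. Then \eqref{eq:expand}--\eqref{eq:hessrho} hold as well.

\smallskip
\emph{Step 2: the new function.}
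Given small $\eta,r_0>0$, Lemma \ref{lem:profile} provides functions $v=v_\beta(\rho)\geq0$, depending on $\beta\geq0$, with $v_0=0$. They vanish for $\rho\geq r_0$ and equal $\beta\rho$ near $0$. The ratio $q=v/\rho$ is non-increasing, and
\begin{equation}\label{eq:v}
v'\geq-\eta(1+v)q-\eta.
\end{equation}
Moreover $\int_0^\infty v_\beta\to\infty$ as $\beta\to\infty$. Once $\eta$ and $r_0$ are fixed, choose a continuous function $\beta(s)\geq0$, supported in the interior of $U$, such that $\int_0^\infty v_{\beta(s)}\geq2$ on $U'$.

Let $\zeta(z)\in[0,1]$ vanish at the tips of the prolongations, and equal $1$ outside their final pieces. Define
\[
\tilde u=u-\zeta(z)\int_\rho^\infty v_{\beta(s)}.
\]
For small $r_0$ the correction is supported inside the coordinate neighborhood, and $\tilde u$ is a continuous family of $C^2$ functions with $\tilde u\leq u$. At the critical points in $U'\times B$ we have $\rho=0$ and $\zeta=1$, so $\tilde u\leq-1$.

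It remains to check (S1)--(S3) at a point where $\tilde u\geq0$. There $u\geq0$, so $\zeta=1$ nearby, and
\begin{equation}\label{eq:jets}
d\tilde u=du+v\,d\rho,\qquad\nabla^2\tilde u=\nabla^2u+v\nabla^2\rho+v'\,d\rho\otimes d\rho.
\end{equation}
Where $\rho=0$ these read $d\tilde u=du$ and $\nabla^2\tilde u=\nabla^2u+\beta|dx|^2$. With $q=\beta$, the estimates below apply there too. By \eqref{eq:rho},
\begin{equation}\label{eq:lyap}
Z(\tilde u)\geq Z(u)\geq c|Z|^2,
\end{equation}
and $|d\tilde u|\leq|du|+C\beta\rho\leq C(1+\beta)|Z|$. This proves (S1).

\smallskip
\emph{Step 3: points where $q$ is large.}
Let $P\subset\ker d\tilde u$ be a 2-plane. We claim that there is $q_0$ such that
\begin{equation}\label{eq:angle}
\tr_P\Pi\geq c\qquad\text{whenever }q\geq q_0.
\end{equation}
As $\Pi\geq0$, it is enough to prove this for the Euclidean metric of the coordinates. It is clear if the kernel of $\Pi$ is one-dimensional. Otherwise $x\neq0$, so that $Z\neq0$, and the kernel is the plane $Q$ spanned by $\p_z$ and $\p_r$. Let $a$ be the norm of the restriction of $d\tilde u$ to $Q$.

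On $Q^\perp$ we have $d\tilde u=du$, which has norm at most $C|Z|$. The component of $Z$ in $Q^\perp$ is $O(|x|)$. So \eqref{eq:lyap} gives $a|Z|\geq c|Z|^2-C|Z||x|$. Evaluating $d\tilde u$ on $\p_r$ gives a second bound, and we obtain
\[
a\geq c|Z|-C|x|,\qquad a\geq q|x|-C|Z|.
\]
If $|x|\leq c|Z|/2C$, the first bound gives $a\geq c|Z|/2$. If not, the second gives $a\geq|Z|$ once $q$ is large. In both cases $a\geq c|d\tilde u|>0$. So some unit vector of $Q$ has distance at least $c$ from $P$. Since $P$ and $Q$ have the same dimension, \eqref{eq:angle} follows.

On $P$ we have $v\,d\rho=-du$, and so the restriction of $d\rho$ to $P$ has norm at most $C\min\{1,1/v\}$. By \eqref{eq:v}, the trace on $P$ of the last term in \eqref{eq:jets} is therefore at least $-C\eta(q+1)$. Using \eqref{eq:hessrho}, \eqref{eq:angle} and $|d\tilde u|\leq C(1+q\rho)$, we find that, for either metric,
\[
\tr_P\nabla^2\tilde u-\Lambda|d\tilde u|\geq cq-C(1+r_0q+\eta q).
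\]
Hence there is $q_1\geq q_0$ with the following property. If $\eta$ and $r_0$ are small enough, then $\tilde u$ is both $g$-admissible and $(g',\Lambda)$-admissible at every point of $\{\tilde u\geq0\}$ where $q\geq q_1$.

\smallskip
\emph{Step 4: points where $q\leq q_1$.}
Here $v\leq q_1r_0$. Since $q$ is non-increasing in $\rho$, we obtain from \eqref{eq:hessrho}, \eqref{eq:v} and \eqref{eq:jets} that
\[
0\leq u-\tilde u\leq q_1r_0^2,\qquad|d\tilde u-du|\leq Cq_1r_0,
\]
\[
\nabla^2\tilde u\geq\nabla^2u-Cq_1r_0-C\eta\big(1+q_1(1+q_1r_0)\big).
\]
With $q_1$ fixed, all the error terms tend to zero with $\eta$ and $r_0$. Admissibility is an open condition, and it is preserved when a non-negative form is added to the Hessian. The sets $\{u_s\geq0\}$ and $\{u_s=0\}$ are compact in $K\times X$. So, for $\eta$ and $r_0$ small, (S2) for $u$ gives (S2) for $\tilde u$ at these points. Where $\tilde u=0$ we have $0\leq u\leq q_1r_0^2$, so in the same way (S3) for $u$ gives (S3) for $\tilde u$.
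\end{proof}

\subsection{Proof of Proposition \ref{pro:thin}}

Choose finitely many charts such that the sets $U_i'\times B_i$ cover all critical points, and order them so that $\kappa_1\leq\kappa_2\leq\cdots$. Starting from the stage $f_s$, apply Lemma \ref{lem:lower} to each chart in turn. Its hypothesis holds at the $i$-th step. Indeed, a critical point with $f_s<\kappa_i$ lies in some $U_j'\times B_j$, and then $\kappa_j<f_s<\kappa_i$, so that $j<i$.

We end with a stage $u_s$ that is negative at all critical points. By (S1), $du_s\neq0$ on $\{u_s\geq0\}$. This property is $C^2$-open, and so are (S2) and (S3). We may therefore approximate $u_s$ by a smooth family that still equals $f_s$ near $\p X$. The domains $\{u_s\leq1-t\}$, $t\in[0,1]$, then form an isotopy starting at $X$, which we parametrize by embeddings $h_{s,t}$. Assertions i) and ii) are (S2) and (S3). \qed

\section{Ancillary results and tools}\label{sec:tools}

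\subsection{Metrics and functions}

Under the conformal change $\hat g=e^{2Af}g$ we have
\begin{equation}\label{eq:confhess}
\hat\nabla^2f=\nabla^2f-2A\,df\otimes df+A|df|^2g.
\end{equation}
So for $A\geq0$ this change preserves the admissibility of $f$. If $f$ is admissible at its critical points, it becomes admissible everywhere when $A$ is large.

\begin{lem}\label{lem:TF}
The spaces $\mT(X)$ and $\mF(X)$ are weakly homotopy equivalent.
\end{lem}

\begin{proof}
Consider the space of pairs $(g,f)$ in which $f$ is a $g$-admissible defining function. It is open in $\mT(X)\times\mF(X)$, so both projections are Serre microfibrations. A microfibration with weakly contractible fibres is a Serre fibration \cite[Lemma 2.2]{Wei}, and hence a weak equivalence. It remains to examine the fibres.

Fix $g$. The functions $(e^{Af}-1)/A$ deform any compact family of admissible defining functions to strictly 2-psh ones. These form a convex set, which is nonempty by Lemma \ref{lem:def}.

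Fix $f$. By \eqref{eq:confhess}, the fibre is weakly equivalent to the space $E$ of metrics for which $f$ is admissible at its critical points. Take any compact family of metrics $g$. Let $B$ be the Hessian of $f$, regarded as a self-adjoint endomorphism, and let $\mu_1\leq\mu_2\leq\cdots$ be its eigenvalues. Choose $c>0$ with $\mu_2>c$ at all critical points. Let $\chi\geq0$ be smooth, equal to $1$ on $(-\infty,0]$ and to $0$ on $[c,\infty)$. Consider the metrics
\[
g_A=g\big((1+A\chi(B))\,\cdot\,,\cdot\big),\qquad A\geq0.
\]
At a critical point, passing to $g_A$ replaces $\mu_1$ by $\mu_1/(1+A\chi(\mu_1))$ and leaves the other eigenvalues unchanged. So this deformation preserves $E$, and for large $A$ it takes the whole family into $E$. As the space of all metrics is convex, $E$ is weakly contractible.
\end{proof}

\subsection{Conformal deformation to negative curvature}

\begin{lem}\label{lem:neg}
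Let $f$ be a strictly 2-psh defining function for $g$. Then the metrics $e^{2Af}g$, $A\geq0$, are tame. For large $A$ they have negative sectional curvature and convex boundary.
\end{lem}

\begin{proof}
Tameness follows from \eqref{eq:confhess}. The sectional curvature of $\hat g=e^{2Af}g$ on a plane $P$ is given by
\[
e^{2Af}\,\widehat{\sec}(P)=\sec(P)-A\tr_P\nabla^2f-A^2\big(|df|^2-|df|_P|^2\big),
\]
where $df|_P$ is the restriction to $P$. This is negative for large $A$. Along $\p X$, where $f=0$, the second fundamental form increases by $A|df|\,g$.
\end{proof}

\begin{prop}\label{pro:shrink}
Let $(X_s,g_s)_{s\in K}$ be a bundle of simply connected tame manifolds, and let $g_s'$ be any fibrewise metric. Then there are isotopies of domains $X_{s,r}\subset X_s$ and families of tame metrics $g_{s,r}$ on $X_{s,r}$, for $r\in[0,1]$, with these properties. At $r=0$ we have $(X_{s,0},g_{s,0})=(X_s,g_s)$. At $r=1$ we have $g_{s,1}=g_s'$, and $X_{s,1}$ is an arbitrarily small ball with convex boundary.
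\end{prop}

\begin{proof}
By Lemmas \ref{lem:def} and \ref{lem:neg}, we first deform $g_s$ through tame metrics to a metric $\hat g_s$ with negative sectional curvature and convex boundary. Then $(X_s,\hat g_s)$ is a compact, simply connected length space of non-positive curvature. By the Cartan--Hadamard theorem \cite[II.4.1]{BrH}, it is contractible and its geodesics are unique. So we can choose interior points $p_s\in X_s$ smoothly in $s$.

The function $w_s=d_{\hat g_s}(p_s,\cdot)^2$ is smooth with positive definite Hessian. By convexity, the geodesics issuing from $p_s$ meet $\p X_s$ transversally. Apply the construction of Lemma \ref{lem:def} to $w_s$, with a thin collar. Both functions in the regularized maximum increase along these geodesics. We thus obtain a strictly 2-psh defining function $\varphi_s$ for $\hat g_s$ whose only critical point is a nondegenerate minimum at $p_s$.

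Now shrink $X_s$ through the sublevel sets of $\varphi_s$, which are tame for $\hat g_s$. The Hessian at a critical point does not depend on the metric. So on a small enough sublevel set, $\varphi_s$ has positive definite Hessian for every metric on the segment from $\hat g_s$ to $g_s'$. We finish by following that segment.
\end{proof}

\section{Proof of Theorems \ref{thm:A} and \ref{thm:B}}\label{sec:genus}

The remaining ingredient is the following.

\begin{prop}\label{pro:handle}
If $X^3$ is an orientable handlebody, then $\mT(X)$ and $\mF(X)$ are weakly contractible.
\end{prop}

By Lemma \ref{lem:TF} the two assertions are equivalent. We argue by induction on the genus.

\subsection{Basis of the induction: the ball}

The Euclidean metric $g_E$ on $D^3$ is tame. Let $g_s$ be a family in $\mT(D^3)$, and apply Proposition \ref{pro:shrink} with $g_s'=g_E$. After parametrizing the domains, we see that $g_s$ is homotopic in $\mT(D^3)$ to $e_s^*g_E$, where the $e_s\colon D^3\to\R^3$ are embeddings with convex image. Interpolating support functions, we deform the images to $D^3$ through convex domains. So we may assume that $e_s\in\Diff(D^3)$. By Hatcher's theorem \cite{Hat}, the inclusion $O(3)\to\Diff(D^3)$ is a homotopy equivalence. So we may assume that $e_s\in O(3)$, and then the family $e_s^*g_E$ is constant.

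\subsection{The induction argument, I: cutting along discs}

From now on $X$ has positive genus, and Proposition \ref{pro:handle} is assumed for all smaller genera.

We will use a simple way of normalizing functions near the boundary. Let $f$ range over a compact subset of $\mF(X)$, and let $f_*$ be a fixed defining function. In a collar coordinate $t\geq0$, choose a cutoff $\chi(t)$ that equals $1$ near $0$, is supported in $\{t<\e\}$, and has $|t\chi'|\leq\e$. Then $\chi'\,(f_*-f)=O(\e)$, so for small $\e$ the functions
\begin{equation}\label{eq:collar}
f+\lambda\chi\,(f_*-f),\qquad\lambda\in[0,1],
\end{equation}
have no critical points in the collar and belong to $\mF(X)$. Functions that already equal $f_*$ near $\p X$ are not changed. Thus prescribing the germ along $\p X$ does not change the weak homotopy type of $\mF(X)$.

\begin{defi}
A \emph{neck} is an embedding $\nu\colon D^2\times(-1,1)\to X$, with coordinates $(x,z)$, such that $\nu^{-1}(\p X)=\p D^2\times(-1,1)$ and the \emph{central disc} $\{z=0\}$ is non-separating. A defining function $f$ is \emph{radial} on $\nu$ if there is $\eta>0$ such that, for $|z|<\eta$,
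\[
x\cdot\p_xf>0\ \text{ when }x\neq0,\qquad\p_x^2f>0\ \text{ when }x=0.
\]
For a finite set $\Delta$ of necks with disjoint central discs, let $\mF_\Delta\subset\mF(X)$ consist of the functions that are radial on all of them. A compact family in $\mF_\Delta$ is always understood to admit a common $\eta$.
\end{defi}

Being radial is preserved by convex combinations whose coefficients depend on $z$. The critical points of a radial function in $\{|z|<\eta\}$ automatically satisfy the condition that defines $\mF(X)$.

\begin{lem}\label{lem:cut}
If $\Delta\neq\emptyset$, then $\mF_\Delta$ is weakly contractible.
\end{lem}

\begin{proof}
Let $f_s$ be a family in $\mF_\Delta$, with $\eta$ so small that the slabs $\{|z|<\eta\}$ are disjoint. Interpolating with a cutoff in $z$, we deform the family so that
\[
f_s=(|x|^2-1)(1+z^2)\qquad\text{for }|z|\leq\eta/2
\]
in each neck. By \eqref{eq:collar}, we may also assume that the $f_s$ all agree near $\p X$.

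Let $Y$ be the manifold with corners obtained by removing the slabs $\{|z|<\eta/4\}$ from $X$. Outside $Y$ and on a collar of $\p Y$, all the $f_s$ coincide with a single function $f_*$. There is a vector field $W$ that points outward along $\p Y$ and satisfies $W(f_*)>0$ on a thin collar. Near the faces $z=\pm\eta/4$ one can take $W=x\cdot\p_x\mp\p_z$.

Let $\chi\colon X\to[0,1]$ vanish outside $Y$ and near $\p Y$, equal $1$ on $Y$ minus the collar, and satisfy $W(\chi)\leq0$ on the collar. The functions $f_s-A\chi$, $A\geq0$, lie in $\mF_\Delta$. For large $A$, the sublevel set
\[
Y'=\{f_s-A\chi\leq-A/2\}
\]
is independent of $s$, and it is a copy of $Y$ with rounded corners. Since the central discs are non-separating, every component of $Y'$ is a handlebody of smaller genus than $X$. On each component, the functions $f_s-A\chi+A/2$ form a family of class $\mF$ with a fixed germ along the boundary. By the inductive hypothesis and \eqref{eq:collar}, this family can be contracted while keeping the germ fixed. The contraction extends to $X$ by the function $f_*-A\chi$.

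Starting from $f_*$ and filling in $Y'$ in the same way shows that $\mF_\Delta\neq\emptyset$.
\end{proof}

Let $L$ be a finite simplicial complex with barycentric coordinates $\xi_a$. For a vertex $a$, set
\[
L_a=\{\xi_a\geq\xi_b\text{ for all }b\}.
\]
These are subcomplexes of the barycentric subdivision, they cover $L$, and several of them meet exactly when the corresponding vertices span a simplex. A \emph{labelling} assigns to each vertex $a$ a nonempty finite set $\Delta_a$ of necks. We require that distinct necks assigned to equal or adjacent vertices have disjoint central discs. A map $F\colon L\to\mF(X)$ is \emph{carried} by the labelling if $F(L_a)\subset\mF_{\Delta_a}$ for all $a$.

For every simplex, the intersection of the spaces $\mF_{\Delta_a}$ over its vertices is weakly contractible by Lemma \ref{lem:cut}. By induction over the simplices of the barycentric subdivision, every labelling therefore carries a map, and any two maps carried by the same labelling are homotopic.

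\begin{lem}\label{lem:carry}
A map carried by a labelling is null-homotopic in $\mF(X)$.
\end{lem}

\begin{proof}
We may assume that each vertex $a$ has a single neck $\nu_a$, with central disc $D_a$, and that adjacent vertices have disjoint discs. To arrange the latter, replace repeated necks one at a time by parallel copies, as in the exchange described below. Choose a neck $\nu_0$ whose central disc $D_0$ is transverse to all the $D_a$.

Suppose that some $D_a$ meets $D_0$. Each circle or arc of intersection cuts off a subdisc of $D_0$. Among all these subdiscs, for all vertices, choose one of least area. Call it $E$, and let $a$ be its vertex. By minimality, $D_a$ misses the interior of $E$. If $b$ is adjacent to $a$, then $D_b$ misses $E$, since it is disjoint from $D_a$ and would otherwise cut off a smaller subdisc.

Perform surgery on $D_a$ along $E$, and push the result off $D_a$. If $E$ is cut off by a circle, we get a sphere and a disc whose boundary is parallel to $\p D_a$. If it is cut off by an arc, we get two discs, whose boundaries add up to the class of $\p D_a$ in $H_1(\p X;\mathbb Z/2)$. In either case one of the new discs, say $D_a'$, is non-separating. It is disjoint from $D_a$ and from the adjacent discs $D_b$, and it meets $D_0$ in fewer components than $D_a$ does.

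Let $\nu_a'$ be a neck around $D_a'$. Assigning $\{\nu_a,\nu_a'\}$ to $a$ gives a labelling. A map that it carries is carried both by the old labelling and by the one in which $\nu_a'$ replaces $\nu_a$. So we may exchange $\nu_a$ for $\nu_a'$ without changing the homotopy class of the carried maps.

After finitely many exchanges, all the $D_a$ are disjoint from $D_0$. Then $a\mapsto\{\nu_a,\nu_0\}$ is a labelling. A map that it carries takes values in $\mF_{\{\nu_0\}}$, and is null-homotopic by Lemma \ref{lem:cut}.
\end{proof}

\subsection{The induction argument, II: finding the discs}

To complete the induction, it is now enough to prove the following.

\begin{lem}\label{lem:find}
Every map $S^m\to\mF(X)$ is homotopic to a map carried by a labelling of some triangulation of $S^m$.
\end{lem}

\begin{proof}
We may assume that the map is a generic family $f_s$. Let $Z_s$ be its gradient for a fixed metric.

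\smallskip
\emph{Step 1: the skeleton.}
Let $\tau_s(x)\in[0,\infty]$ be the time that the forward orbit of $x$ takes to reach $\p X$. It is continuous in $(s,x)$. The set $\Gamma_s=\{\tau_s=\infty\}$ consists of the critical points and the orbits converging to them. By Section \ref{subs:flow}, at most two non-constant orbits converge to each critical point in forward time. So $\Gamma_s$ is a finite graph. The backward flow pushes $X$ into any neighborhood of $\Gamma_s$. Since $X$ is not simply connected, $\Gamma_s$ contains a cycle.

\smallskip
\emph{Step 2: discs adapted to the flow.}
Let $t$ be a regular value of $f_s$, and let $B\subset\{f_s=t\}$ be a closed disc with $\p B\cap\Gamma_s=\emptyset$. The forward orbits of $\p B$ form an annulus that ends on $\p X$. Close it off with a shallow cup, obtained by pushing the interior of $B$ slightly backward along the flow. This gives a properly embedded disc $D(B)$, on which $f_s$ has exactly one critical point, a nondegenerate minimum. The same holds on nearby parallel discs. By the Morse lemma with parameters, there are coordinates near $D(B)$ in which $f_s=a(z)(1-|x|^2)$ with $a<0$. So if $D(B)$ is non-separating, it is the central disc of a neck on which $f_s$ is radial.

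Call a point of $\Gamma_s\cap\{f_s=t\}$ \emph{good} if $D(B)$ is non-separating for all small discs $B$ around it. Fix $s_0$, and take a regular value $t_0$ that is attained at a point of a cycle in $\Gamma_{s_0}$. If $B_0$ is a small disc around that point, then $D(B_0)$ crosses the cycle exactly once, and so is non-separating.

For $(s,t)$ near $(s_0,t_0)$, the disc $B_0$ deforms to a disc $B\subset\{f_s=t\}$ for which $D(B)$ is still non-separating. Let $B_1,\dots,B_k\subset B$ be small discs around the points of $\Gamma_s\cap B$. The rest of $B$ flows to $\p X$, so
\[
[\p D(B)]=\sum_i[\p D(B_i)]\qquad\text{in }H_1(\p X;\mathbb Z/2).
\]
Hence one of these points is good.

We can therefore cover $S^m$ by the interiors of finitely many compact sets $U_i$, and choose distinct numbers $t_{ij}$ for $j=0,\dots,m$, with the following property. For $s\in U_i$, the level $t_{ij}$ is regular and contains a good point. Enumerate the pairs $(i,j)$ by an index $\alpha=1,2,\dots$, in such a way that $t_\alpha$ increases, and write $U_\alpha=U_i$. Choose $\e>0$ such that the intervals $[t_\alpha-\e,t_\alpha+\e]$ are disjoint and consist of regular values of $f_s$ for $s\in U_\alpha$.

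\smallskip
\emph{Step 3: making the discs disjoint.}
We choose numbers $0=T_0<T_1<T_2<\cdots$ inductively. For each $s\in U_\alpha$, a small disc $B$ around a good point of the level $t_\alpha$ has these properties: $D(B)$ is non-separating, $\tau_s>T_{\alpha-1}$ on $B$, and $\tau_s$ is bounded on $\p B$. They persist for nearby $s$. By compactness there is $T_\alpha$ such that, for every $s\in U_\alpha$, such a disc can be found with $\tau_s<T_\alpha$ on $\p B$.

For $s\in U_\alpha$, let $O_\alpha(s)$ be the set of points $x$ whose orbit crosses the level $t_\alpha$ at a point $y$ with $\tau_s(y)>T_{\alpha-1}$, and which satisfy one of the two conditions
\[
|f_s(x)-t_\alpha|<\e,\qquad\text{or}\qquad f_s(x)>t_\alpha\ \text{ and }\ \tau_s(y)<T_\alpha.
\]
These conditions are open in $(s,x)$, and the disc $D(B)$ just chosen lies in $O_\alpha(s)$.

For $\alpha<\beta$, the sets $O_\alpha(s)$ and $O_\beta(s)$ are disjoint. Indeed, a common point has $f_s>t_\alpha+\e$. So its orbit crosses the level $t_\alpha$ with $\tau_s<T_\alpha$, and later crosses the level $t_\beta$ with $\tau_s>T_{\beta-1}\geq T_\alpha$. This is impossible, as $\tau_s$ decreases along orbits.

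\smallskip
\emph{Step 4: the labelling.}
For each $s_0$, pick $i$ with $s_0$ in the interior of $U_i$. For each $j$, let $\alpha=(i,j)$. We have found a neck $\nu(s_0,j)$ on which $f_{s_0}$ is radial, with central disc in $O_\alpha(s_0)$. Let $\chi_{s_0,j}$ be a cutoff that equals $1$ near this disc and has support in $O_\alpha(s_0)$. Choose a neighborhood $V(s_0)\subset U_i$ of $s_0$ so small that, for all $s\in V(s_0)$ and all $j$:
\begin{itemize}
\item the support of $\chi_{s_0,j}$ lies in $O_\alpha(s)$;
\item $f_s+\lambda\chi_{s_0,j}(f_{s_0}-f_s)\in\mF(X)$ for all $\lambda\in[0,1]$.
\end{itemize}

Let $L$ be the barycentric subdivision of a fine triangulation of $S^m$, so that the closed star of each vertex $a$ lies in some $V(s_a)$. Let $j(a)\in\{0,\dots,m\}$ be the dimension of the simplex of which $a$ is the barycentre. Adjacent vertices have different values of $j$. By Step 3, their cutoffs $\chi_a=\chi_{s_a,j(a)}$ have disjoint supports. Hence $a\mapsto\{\nu(s_a,j(a))\}$ is a labelling, and
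\[
f_s+\lambda\sum_a\min\{1,(m+1)\xi_a(s)\}\,\chi_a\,(f_{s_a}-f_s),\qquad\lambda\in[0,1],
\]
is a homotopy in $\mF(X)$. On $L_a$ we have $\xi_a\geq1/(m+1)$. So for $\lambda=1$ and $s\in L_a$, the function equals $f_{s_a}$ near the central disc of $\nu(s_a,j(a))$. The final map is therefore carried by the labelling.
\end{proof}

Lemmas \ref{lem:cut}, \ref{lem:carry} and \ref{lem:find} show that $\mF(X)$ is nonempty and that every map $S^m\to\mF(X)$ is null-homotopic. This proves Proposition \ref{pro:handle}.

\subsection{Conclusions}

Both theorems follow from a single statement.

\begin{prop}\label{pro:final}
Let $X^3$ be an orientable handlebody, and let $(g_s')_{s\in D^k}$, $k\geq0$, be a family of metrics. Suppose that for $s\in\p D^k$ the metric $g_s'$ has mean-convex boundary and no horizons. Then there is a family of embeddings $h_{s,t}\colon X\to X$, $t\in[0,1]$, with $h_{s,0}=\mathrm{id}$, such that $(h_{s,t}(X),g_s')$ has mean-convex boundary and no horizons whenever $s\in\p D^k$ or $t=1$.
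\end{prop}

\begin{proof}
By Proposition \ref{pro:horizon}, $g_s'$ is tame for $s\in\p D^k$. By Proposition \ref{pro:handle}, there is a family of tame metrics $(g_s)_{s\in D^k}$ that agrees with $g_s'$ on $\p D^k$. Choose $\kappa\geq0$ with $\Ric_{g_s'}\geq-2\kappa^2$ for all $s$, and apply Proposition \ref{pro:thin} with $\Lambda=2\kappa$. For $s\in\p D^k$, the domains $h_{s,t}(X)$ are mean-convex and lie in a manifold without horizons. For $t=1$ they have $H>2\kappa$, and so have no horizons by Lemma \ref{lem:Frankel}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
If $\mM_\mC(X)\neq\emptyset$, then $X$ is a handlebody by Corollary \ref{cor:handle}. Conversely, let $X$ be a handlebody. Represent a map of pairs $(D^k,\p D^k)\to(\mR_\mC(X),\mM_\mC(X))$ by a family $g_s'$, and apply Proposition \ref{pro:final}. The metrics $h_{s,t}^*g_s'$ still satisfy $\mC$, so they give a homotopy of maps of pairs that ends in $\mM_\mC(X)$. Hence the inclusion is a weak equivalence.

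The condition $\mC$ defines an open, diffeomorphism-invariant differential relation on metrics, and $X$ has nonempty boundary. By Gromov's $h$-principle for open manifolds \cite[7.2]{EM}, $\mR_\mC(X)$ is weakly equivalent to the space of formal solutions. For a fixed 1-jet of the metric, the curvature tensor is a surjective affine function of the 2-jet. Since $TX$ is trivial, the space of formal solutions is therefore equivalent to the space of continuous maps $X\to\mC$. In particular it is nonempty.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
The first assertion is Corollary \ref{cor:handle}. Consider a family of handlebodies in $(N,g_N)$ parametrized by $D^k$, which are mean-convex and without horizons over $\p D^k$. As $D^k$ is contractible, they are the images of a family of embeddings $e_s\colon X\to N$. Apply Proposition \ref{pro:final} to $g_s'=e_s^*g_N$. The domains $e_s(h_{s,t}(X))$ give a homotopy of maps of pairs, ending in the space of mean-convex domains without horizons.
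\end{proof}

Corollary \ref{cor:Ric} follows from Theorem \ref{thm:A} and Lemma \ref{lem:Frankel}, because positive Ricci curvature and positive sectional curvature are convex conditions. Corollary \ref{cor:R3} follows from Theorem \ref{thm:B}, because $\R^3$ contains no closed minimal surfaces.

\section{Motion through two-convex spheres}\label{sec:spheres}

\begin{proof}[Proof of Theorem \ref{thm:C}]
Let $(\Sigma_s)_{s\in S^m}$ be a family of two-convex spheres in $\R^n$, and let $X_s$ be the domains that they bound. These are simply connected by van Kampen's theorem. They are tame for the Euclidean metric $g_E$, since $|x|^2$ is strictly 2-psh.

Apply Proposition \ref{pro:shrink} with $g_s=g_s'=g_E$. We obtain domains $X_{s,r}\subset\R^n$ with tame metrics $g_{s,r}$, parametrized by $K=S^m\times[0,1]$. The metrics equal $g_E$ for $r=0$ and for $r=1$. Moreover $X_{s,0}=X_s$, and the domains $X_{s,1}$ are convex. A family of convex domains can be parametrized radially, so the bundle of domains over $K$ is trivial.

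We may thus apply Proposition \ref{pro:thin} over $K$, with the tame family $g_{s,r}$, with $g_E$ as the second family, and with $\Lambda=0$. It gives domains $X_{s,r,t}\subset X_{s,r}$, with $X_{s,r,0}=X_{s,r}$, that are two-convex for $g_E$ when $r\in\{0,1\}$ and when $t=1$. Let $(r,t)$ run along three sides of the square,
\[
(0,0)\to(0,1)\to(1,1)\to(1,0).
\]
This deforms $\Sigma_s$, through two-convex embedded spheres, to the convex spheres $\p X_{s,1}$. Linear interpolation of support functions then contracts the family to the unit sphere.
\end{proof}

\appendix

\section{The radial profile}

\begin{lem}\label{lem:profile}
Given $\eta,r_0\in(0,1)$, there are $r_1>0$ and a smooth family of functions $v_\beta\colon[0,\infty)\to[0,\infty)$, $\beta\geq0$, with $v_0=0$, such that:
\begin{enumerate}
\item[i)] $v_\beta(\rho)=\beta\rho$ for $\rho\leq r_1$, and $v_\beta(\rho)=0$ for $\rho\geq r_0$;
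\item[ii)] $v_\beta(\rho)/\rho$ is non-increasing;
\item[iii)] $v_\beta'\geq-\eta(1+v_\beta)v_\beta/\rho-\eta$.
\end{enumerate}
In particular, $\int_0^\infty v_\beta\geq\beta r_1^2/2$.
\end{lem}

\begin{proof}
For small $r_1<r_0/2$ there is a smooth non-decreasing function $w\geq0$ with
\[
w=0\ \text{ on }[0,r_1],\qquad\rho w'\leq\tfrac\eta2(1+w),\qquad w\geq\frac4{\eta r_0}\ \text{ on }[r_0/2,\infty).
\]
Indeed, the second condition lets $\log(1+w)$ grow like $\frac\eta2\log\rho$. Let $\chi$ be non-increasing, equal to $1$ on $[0,r_0/2]$ and to $0$ on $[r_0,\infty)$, with $|\chi'|\leq4/r_0$. Set
\[
\bar v=\frac{\beta\rho}{1+\beta\rho w},\qquad v_\beta=\chi\bar v.
\]
Properties i) and ii) are immediate. Since $\bar vw\leq1$,
\[
\bar v'\geq-\bar v^2w'\geq-\frac\eta2\,\frac{\bar v(1+\bar v)}\rho.
\]
Where $\chi\neq1$ we have $\bar v\leq1/w\leq\eta r_0/4<1$. Hence $|\chi'|\bar v\leq\eta$ and $1+\bar v\leq2(1+v_\beta)$ everywhere, and iii) follows.
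\end{proof}

\end{document}
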